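\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\av}{\operatorname*{avg}}
\begin{document}
\title{Exact eigenfunctions scarred by homoclinic and heteroclinic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that, for a generic twice differentiable Hamiltonian perturbation of a cat map, every homoclinic and every heteroclinic orbit scars a sequence of exact, nondegenerate eigenfunctions. Each point of the orbit carries a probability of order $1/|\log\hbar|$, the largest possible, in a disc whose area is a power of $\hbar$. The periodic orbits that it joins keep a finite probability in the classical limit. Quantum unique ergodicity therefore fails for these nonlinear, uniformly hyperbolic maps of the two-dimensional torus.
\end{abstract}
\maketitle

Since Heller found that chaotic eigenfunctions can be enhanced along an unstable periodic orbit (PO) \cite{Heller}, it has been asked which other classical structures a stationary state can single out. Homoclinic and heteroclinic orbits are natural candidates, because they carry the probability escaping from a PO back to it, or on to another one \cite{Ozorio}. Wisniacki, Vergini, Benito and Borondo \cite{WVBB} observed peaks on such orbits in the stadium billiard and related them to quantized phase space areas. Their evidence is numerical and concerns scar functions, that is, time averages of wave packets \cite{Polavieja}, which are spread over several eigenfunctions.

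The rigorous theory of these averages reaches energy widths of order $\hbar/|\log\hbar|$ \cite{EN}, far above the level spacing. For exact eigenfunctions of uniformly hyperbolic (Anosov) diffeomorphisms, a finite weight on a PO is known for linear cat maps, where it comes from large arithmetic degeneracies \cite{FNDB}. The nonlinear examples of Ref.~\onlinecite{Kelmer} concentrate on invariant tori in higher dimension. Those of Ref.~\onlinecite{CKS} use discontinuous maps and a quantization chosen for the purpose. See Ref.~\onlinecite{review} for a recent review.

In this Letter, we prove homoclinic and heteroclinic scarring of \emph{individual} eigenfunctions, in the classical limit and with the optimal order of magnitude. The systems are nonlinear Anosov maps with one degree of freedom. Their Hamiltonian does not depend on $\hbar$ and is quantized by the Weyl rule. To our knowledge, not even a finite weight on a PO had been established for such systems. The main step shows that an arbitrarily small change of the Hamiltonian can return all the flux leaving a scar function to its incoming side.

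Our model is built on a hyperbolic matrix $A\in SL(2,\mathbb Z)$, with Lyapunov exponent $\lambda$, acting on the unit torus. Consider the Banach space of continuous paths $\tau\in[0,1]\mapsto H_\tau$ of real $C^2$ functions, vanishing at both ends, with norm $\max_\tau\|H_\tau\|_{C^2}$. The map $f_H$ is $A$ followed by the flow of $H$. For $2\pi\hbar=1/N$, with $N$ a power of 4, the quantum map $U_N(H)$ on $\mathbb C^N$ is the quantized cat map followed by the Schr\"odinger evolution of the Weyl operators $\Op(H_\tau)$ \cite{BDB}. We set
\[
 T=\lambda^{-1}\log N,\qquad \beta=10^{-7},\qquad \kappa=10^{-4},
\]
making no attempt to optimize these numbers. We take $H$ in an open ball $\mathcal U$ around zero, so small that $f_H$ is Anosov with rates per step between $(1-\beta)\lambda$ and $(1+\beta)\lambda$, in a flat metric adapted to $A$. Let $\Delta_N(y)$ be the disc of radius $N^{-\beta/2}$ around $y$. Our result is the following.

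\emph{There is a dense $G_\delta$ set of $H\in\mathcal U$ with this property. For every homoclinic or heteroclinic orbit $(x_t)_{t\in\mathbb Z}$ of $f_H$, there are a sequence $N\to\infty$ and nondegenerate eigenfunctions of $U_N(H)$ whose Husimi probability measures $\mu_N$ satisfy}
\begin{align}
 T\mu_N(\Delta_N(x_t))&\to\tfrac12\quad\text{for every }t,\label{R1}\\
 T\mu_N(\Delta_N(y))&\to0\quad\text{uniformly for $y$ bounded away from the orbit},\label{R2}\\
 \mu_N&\to\tfrac{\beta}{2}(\delta_-+\delta_+)+(1-\beta)\,dx\quad\text{weakly}.\label{R3}
\end{align}
\emph{Here $\delta_\pm$ are the uniform probability measures on the POs approached as $t\to\pm\infty$. Moreover, for any $H\in\mathcal U$ and any fixed point $x_t$ of such an orbit, all eigenfunctions obey $\mu_N(\Delta_N(x_t))=O(1/T)$.}

The peaks thus exceed the uniform background by a factor of order $N^\beta/T$. By (\ref{R2}), they select one orbit among all those lying on the same stable and unstable manifolds.

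We prove the upper bound at the end. The existence part rests on a closing statement. \emph{Let $H\in\mathcal U$ be smooth and vanish near $\tau=1$. Choose an orbit $(x_t)$ as above and any real $\theta$. For all large $N$ there is $H^{(N)}$ with}
\begin{equation}
 \|H^{(N)}-H\|=O(T^{-1/3}),\qquad \sup|\nabla(H^{(N)}-H)|=O(N^{-1/2}),\label{close}
\end{equation}
\emph{such that $e^{i\theta}$ is a simple eigenvalue of $U_N(H^{(N)})$ and the eigenfunctions obey (\ref{R1})--(\ref{R3}).}

To see that this suffices, recall that $f_H$ is conjugate to $A$ by a homeomorphism depending continuously on $H$ \cite{Bowen}. The orbits in question are therefore continuations of countably many orbits of $A$. Fix one of them and $\epsilon>0$. Consider the set of $H$ for which some $N>1/\epsilon$ has a nondegenerate eigenfunction satisfying, with error less than $\epsilon$, Eq.~(\ref{R1}) for $|t|\le1/\epsilon$, Eq.~(\ref{R2}) at distance at least $\epsilon$ from the orbit, and Eq.~(\ref{R3}) in a metric for weak convergence. This set is open, since simple eigenvectors vary continuously. It is dense by the closing statement, because by shadowing the perturbation (\ref{close}) moves the orbit by only $O(N^{-1/2})$. Baire's theorem, applied to all the orbits and to $\epsilon=\frac12,\frac13,\dots$, gives the result.

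From now on $H$ is smooth, $f=f_H$ and $U=e^{-i\theta}U_N(H)$. The positive constants $C,c,\gamma$ may depend on $H$ and may change from line to line.

We use the following classical facts \cite{Bowen}. For a small $\epsilon_0$ and an integer interval $I$, let $D_I(y)$ be the set of points whose orbits stay within $\epsilon_0$ of that of $y$ during $I$. Its area is comparable to $1/J_I$, where the expansion factor $J_I$ over $I$ varies by a bounded factor on the set. Every small square lies in such a set of comparable area. Orbits that are close during $I$ are exponentially close away from its ends. The stable and unstable directions are Lipschitz. Finally, if $S,S'$ are unions of cylinders of a Markov partition, defined on time intervals separated by a gap $j$, their areas satisfy
\begin{equation}
 |S\cap S'|=|S|\,|S'|\,[1+O(e^{-cj})].\label{mix}
\end{equation}

Our scar functions start from a classical density. Let $0\le\eta\le1$ be smooth, equal to 1 within $\epsilon_0/2$ of the origin and to 0 beyond $\epsilon_0$. Put $n_0=\lfloor\beta T\rfloor$ and $I_0=[-n_0,n_0]$. For each interval $I\subset I_0$, let $\chi_I(y)$ be $\prod_{j\in I}\eta(f^jy-x_j)$ normalized to have mean one. Define
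\begin{equation}
 \chi=1+c_0\chi_{I_0}+T^{-4}\sum_{I\subset I_0}\chi_I,\qquad \chi_t=\chi\circ f^{-t},\label{chi}
\end{equation}
with $c_0\approx1$ fixed below. The mean is $\bar\chi=1+c_0+O(T^{-2})$, and $|\partial^k\chi|\le C_kN^{3\beta+2\beta k}$. The last sum has negligible mass. Its purpose is to ensure a condition of Muckenhoupt type \cite{Muck}: for all $t$ and all squares $B$,
\begin{equation}
 \av_B\chi_t\le CT^4\min_B\chi_t.\label{A1}
\end{equation}

Indeed, large squares are trivial, and for a small one $f^{-t}B$ lies in a set $D_{I'}(y)$ of comparable area. With $J_\emptyset=1$, we have
\begin{equation}
 \av_{D_{I'}(y)}\chi_I\le CJ_{I\cap I'}.\label{vol}
\end{equation}
For overlapping intervals this follows from the area estimate for $I\cup I'$. For disjoint ones it follows from (\ref{mix}), since each set $D_I$ is covered by boundedly many cylinders of comparable area. If the average is not zero, $D_{I'}(y)$ follows $(x_t)$ within $3\epsilon_0$ during $I\cap I'$. It then does so within $\epsilon_0/2$ once a bounded number of steps is removed at each end. The term of (\ref{chi}) for this shorter interval, or the constant 1 if it is empty, is at least $cT^{-4}J_{I\cap I'}$ on $D_{I'}(y)$. Summing over $I$ proves (\ref{A1}).

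Call a time $t$ \emph{outer} if $|t|\ge(\frac12+\frac\kappa4)T$. For a parallelogram $B$ of bounded shape and size $N^{-1/2-\kappa/8}$,
\begin{equation}
 \av_B\chi_t=\bar\chi+O(N^{-\gamma})\qquad(t\text{ outer}).\label{equi}
\end{equation}
To see this, approximate $B$ from inside and outside by cylinders on the times $|j|\le(\frac12+\frac\kappa6)T$, whose diameters are below $N^{-1/2-\kappa/7}$. Approximate $\chi$ uniformly by a function constant on cylinders on the times $|j|\le10\beta T$. Then apply (\ref{mix}), with a gap proportional to $T$.

Let us now turn to quantum mechanics. We rescale the torus to side $\sqrt N$, so that a Planck cell has unit area. The coherent states satisfy $\int|z\rangle\langle z|\,dz=1$. We identify a state $v$ with the function $v(z)=\langle z|v\rangle$, and write $|v|_B$ and $\langle v,v'\rangle_B$ for the norm and scalar product in $L^2(B)$. Conversely, a function $e$ defines a state $\hat e=\int e(z)|z\rangle dz$, with $\|\hat e\|\le|e|$.

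A symbol has \emph{scale} $\varrho$ if $|\partial^ka|\le C_k\varrho^{-k}$. For scales above $N^{0.001}$ the usual calculus applies \cite{Zworski,BDB}. The operators are bounded and do not connect distant packets, $\Op(a)\Op(a')=\Op(aa')+O(1/\varrho\varrho')$, and Egorov's theorem reads $U\Op(a)U^{-1}=\Op(a\circ f^{-1})+O(N^{-1/2})$. Gaussian packets within a distance $\varrho$ of a classical orbit follow the linearized dynamics, up to a common phase and an error $O(N^{-1/2}\varrho^3)$ per step \cite{CR}. In particular, $X=\Op(\chi)$ satisfies $X\ge\frac12$ and $X^{-1}=\Op(1/\chi)+O(N^{-1/2})$.

Take a centered complex Gaussian vector $\xi$ with covariance $X$. Take a smooth $0\le\alpha\le1$, equal to 1 on $|s|\le\frac12+\frac\kappa2$ and supported in $|s|<\frac12+\kappa$, and fix $c_0$ by $(1+c_0)\int\alpha^2=2c_0$. The scar functions are random versions of the time averages of Ref.~\onlinecite{Polavieja},
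\begin{equation}
 \psi_\tau=T^{-1/2}\sum_{|t|\le n}\alpha\Big(\frac{t+\tau}{T}\Big)U^t\xi,\qquad r_\tau=\partial_\tau\psi_\tau,\qquad -1\le\tau\le0,\label{psi}
\end{equation}
where $n=\lceil(\frac12+\kappa)T\rceil+1$. Since $U\psi_0=\psi_{-1}$, we obtain an eigenfunction if a small Hamiltonian can drive $\psi_{-1}$ back to $\psi_0$.

The statistics of (\ref{psi}) are governed by the kernels $K_{tt'}(z',z)=\langle z'|U^tXU^{-t'}|z\rangle$, with $|t|,|t'|\le n$. Put $j=t-t'$. Let $\Theta=C$ for outer $t$, and $\Theta=CN^{3\beta}$ otherwise. We claim that
\begin{align}
 K_{tt}(z',z)&=\bar\chi\langle z'|z\rangle+O(N^{-\gamma})&&(t\text{ outer},\ |z-z'|\le T^C),\label{K1}\\
 |K_{tt'}(z',z)|&\le\Theta e^{-\lambda|j|/3}+N^{-\gamma},\label{K2}\\
 \int_B|K_{tt'}(z,z)|\,dz&\le\Theta\,d\,e^{-\lambda|j|/3}+N^{-\gamma}d^2&&(j\ne0),\label{K3}
\end{align}
where $B$ is any square of side $1\le d\le N^{0.01}$. The proof also applies to $\chi=1$, $X=1$, in which case all times count as outer. It combines Egorov's theorem with mixing, as Bouclet and De Bi\`evre did for coherent states \cite{BDB}.

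Let $a$ have scale $N^{0.49}$, let $|t|\le0.501T$, and let $g,g'$ be normalized Gaussian packets with widths between $N^{-0.011}$ and $N^{0.011}$. If their centers are within $2N^{0.06}$, then
\begin{equation}
 \langle g'|U^t\Op(a)U^{-t}|g\rangle=\int(a\circ f^{-t})\,w+O(N^{-1/4}),\label{E}
\end{equation}
where $w$ is their cross Wigner function. If the centers are more than $N^{0.06}/2$ apart, the left side is $O(N^{-1/4})$. For the proof, let $\min(|t|,\lfloor0.02T\rfloor)$ steps act on the packets and the others on $a$, which gives a symbol of scale $N^{0.008}$. In the distant case the packets end up with sizes below $N^{0.032}$ and separation above $N^{0.039}$. In the near case they stay within $N^{0.081}$ of one orbit, and the Weyl calculus is exact for the linearized map. Replacing that map by the true one costs $O(N^{-1/2+0.162})\int|w|$, and $\int|w|\le CN^{0.011}$.

Suppose $t\ge0$; otherwise exchange the two directions in what follows. Take linear canonical coordinates $(u,s)$ along the unstable and stable directions at a point near the packets. The gradient of $a\circ f^{-t}$ is $O(N^{0.012})$, while its unstable component is $O(N^{-0.49})$. Across the packets the unstable direction turns by $O(N^{-0.44})$. We may therefore set $u=0$ in the symbol and integrate $w$ over $u$. The right side of (\ref{E}) becomes
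\begin{equation}
 \int(a\circ f^{-t})(0,s)\,\overline{g'(s)}\,g(s)\,ds+O(N^{-1/4}),\label{srep}
\end{equation}
with the wave functions in the $s$ representation.

For $|j|\le T/100$, apply this with $a=N^{-3\beta}\chi$, $g'=|z'\rangle$ and $g=U^j|z\rangle$. Only the near case contributes. There $f^j$ acts, up to negligible errors, as $(u,s)\mapsto(Ju+u_0,s/J+s_0)$, with $|J|$ exponentially large or small in $j$ and bounded away from 1 for $j\neq0$. The same affine map serves for all $z\in B$. Hence $|g'g|$ is a Gaussian of width at least $c\min(1,1/|J|)$ and mass at most $C\min(|J|,1/|J|)^{1/2}$. When $z'=z$ and $j\ne0$, the mass has an extra factor $e^{-c(s_z-s_*)^2}$, where $s_*=s_*/J+s_0$. This factor integrates to $O(d)$ over $B$.

Bounding $\chi_t$ by its maximum now gives (\ref{K2}) and (\ref{K3}) with $\Theta=CN^{3\beta}$. For $|j|\ge\kappa T/10$ their first terms are then absorbed in the second ones. For smaller $|j|$ the width exceeds $N^{-\kappa/9}$, so that for outer $t$ Eq.~(\ref{equi}) allows us to replace $\chi_t$ by a constant. For $j=0$, Eqs.~(\ref{equi}) and (\ref{srep}) give (\ref{K1}).

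For $|j|>T/100$, taking adjoints and reversing time reduces us to $t\ge|t'|$, so that $t\ge T/200$. With $t_1=t-\lfloor T/2\rfloor$, write
\[
 K_{tt'}=\langle v'|U^{t_1}XU^{-t_1}|v\rangle,\qquad v'=U^{-\lfloor T/2\rfloor}|z'\rangle,\qquad v=U^{j-\lfloor T/2\rfloor}|z\rangle.
\]
The middle operator is $N^{3\beta}$ times one of scale $N^{0.004}$. The classical distribution of $v$ lies within $N^{0.491}$ of an unstable curve of length at most $N^{1/2+3\kappa}$. Let $a$ be a cutoff of scale $N^{0.491}$ to this neighborhood. The distribution of $v'$ is made of stable curves of length at most $N^{1/2+\beta}$, stretched by at least $N^{1/2-\beta}$. Each crosses the support of $a$ transversally $O(N^{3\kappa+\beta})$ times, so that this support has probability below $N^{-0.008}$. By (\ref{E}), $\|\Op(a)v'\|=O(N^{-0.004})$ and $\|\Op(1-a)v\|=O(N^{-1/8})$. Since $\Op(a)$ commutes with the middle operator up to $O(N^{-0.4})$, we get $K_{tt'}=O(N^{-0.003})$. This completes the proof of (\ref{K1})--(\ref{K3}).

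To pass from covariances to one realization we use three facts about a standard Gaussian vector $\mathsf g$ \cite{Gauss}. By the Hanson--Wright inequality, outside probability $2e^{-s}$,
\begin{equation}
 |\langle\mathsf g,Z\mathsf g\rangle-\operatorname{Tr}Z|\le C\big(\sqrt s\,\|Z\|_{\rm HS}+s\|Z\|\big).\label{HW}
\end{equation}
By Gaussian isoperimetry, the distance from $\mathsf g$ to a set of probability at least $\frac12$ exceeds $s$ with probability at most $e^{-cs^2}$. By Anderson's inequality, adding an independent vector does not increase the probability of a symmetric convex set. We take $\tau$ on a grid of mesh $N^{-2}$. Each of the $O(N^4)$ properties required below fails with probability $O(N^{-10})$, so one realization has them all.

We first check that $\psi_0$ has the announced scars. By (\ref{E}) and (\ref{K3}), the mean of $|\psi_0(z)|^2$ is $T^{-1}\sum_t\alpha(t/T)^2\chi_t$ smoothed over a Planck cell, up to an error of $L^1$ norm $O(N^{1-\gamma})$. The covariance has norm $O(TN^{3\beta})$, so by (\ref{HW}) the mass of a given set fluctuates by less than $N^{3/4}$. The total mass is $2c_0N(1+o(1))$, and each translate of $c_0\chi_{I_0}$ with $|t|\le T/2$ contributes $c_0N/T$.

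For $|t|\le n_0$ this translate lies within $Ce^{-(1-\beta)\lambda(n_0-|t|)}$ of $x_t$, in the original units. For $|t|\ge n_0-C$, it gives at most a fraction $N^{-\beta/4}$ of its mass to any disc $\Delta_N(y)$. This follows from (\ref{vol}), because such a disc determines the orbit for $\beta T/3$ steps in each direction. The other terms of (\ref{chi}) give the disc a probability $O(T^{-2})$. Since each $x_t$ is isolated in the orbit, we obtain (\ref{R1}) and (\ref{R2}). For $|t|\ge(1+\epsilon)n_0$ the translates equidistribute by (\ref{mix}), because $\chi_{I_0}$ is approximated in $L^1$ using cylinders on the times $|j|\le(1+\epsilon/2)n_0$. Letting $\epsilon\to0$ gives (\ref{R3}).

Next we estimate $\psi_\tau$ and $r_\tau$ locally, dropping the index $\tau$. Choose powers of two
\[
 d_0\approx T^{0.6},\qquad M\approx T^{0.01},\qquad \ell\approx T^q,
\]
where $q$ is a large constant to be fixed later. For all dyadic squares $B$ of side $d_0\le d\le\ell^3$ we claim that
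\begin{equation}
 |\psi|_B\ge cd,\qquad |r|_B\le Cd/T,\qquad |\langle\psi,r\rangle_B|\le CT^{-0.4}|\psi|_B.\label{loc}
\end{equation}
Write $\psi=\psi'+\psi''$, where $\psi''$ collects the outer times. Also, since $X\ge\frac12$, the vector $\psi$ is the sum of a \emph{background} $\zeta$, given by (\ref{psi}) with covariance $\frac12$ in place of $X$, and an independent vector.

For outer $t,t'$, Eq.~(\ref{K1}) and the Cauchy--Schwarz inequality bound the norm of $K_{tt'}$ on $L^2(B)$ by $C$. Equation (\ref{K2}) bounds it by $Cd^2(e^{-\lambda|j|/3}+N^{-\gamma})$. Consequently the covariances of $\psi''$, $Tr$ and $\zeta$ on $B$ have norm $O(\log T)$. By (\ref{K3}) their traces are $O(d^2)$, and that of $\zeta$ is at least $cd^2$. As $d^2/\log T\gg\log N$, Eq.~(\ref{HW}) and Anderson's inequality give the first two bounds in (\ref{loc}). They also give $|\psi''|_B\le Cd$, and hence $|\psi'|_B\le C|\psi|_B$.

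In the mean of $\langle\psi'',r\rangle_B$, the terms $t\ne t'$ contribute $O(d/T)$ by (\ref{K3}). Up to $O(N^{-\gamma})$, the others contribute
\[
 \bar\chi\,d^2T^{-2}\sum_t(\alpha\alpha')\Big(\frac{t+\tau}{T}\Big),
\]
which is smaller than any power of $1/T$ by Poisson summation. This cancellation expresses the local balance between incoming and outgoing flux. By (\ref{HW}), the fluctuation is $O(d\sqrt{(\log T)/T}+\log T)$.

The times in $\psi'$ and in $r$ differ by at least $\kappa T/5$. Their cross covariance on $B$ thus has trace norm $O(N^{-\gamma})$, by (\ref{K2}) and the resolution of the identity. It can be cancelled by adding to $(\psi',r)$ an independent Gaussian pair whose size is a negative power of $N$. Conditioning on the first of the two resulting independent vectors gives $|\langle\psi',r\rangle_B|\le C\sqrt{(\log T)/T}\,|\psi|_B$. This proves (\ref{loc}).

Let us now construct the Hamiltonian. If a symbol $V$ has $C^2$ norm $\epsilon$ in Planck units, $e^{-i\Op(V)}$ is generated by the Hamiltonian $V/2\pi N$. In the original units the latter has $C^2$ norm $O(\epsilon)$ and gradient $O(\epsilon N^{-1/2})$. We call $\epsilon$ the \emph{cost} of $\Op(V)$.

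For $e,p$ supported in a square of side $D$, a symbol of $|\hat e\rangle\langle\hat p|$ is the periodization of the plane Wigner function $V_{e,p}(x)=2\langle\hat p|R_x|\hat e\rangle$, where $R_x$ is the reflection about $x$. Outside the doubled square it has Gaussian tails. For $D\ge d_0$ these are smaller than any power of $1/N$, and we omit such tails below. Inside, each derivative brings down a position or momentum operator centered at $x$, so that
\begin{equation}
 |\partial^kV_{e,p}|\le C_kD^k|e|\,|p|.\label{crude}
\end{equation}

The random background allows us to do much better. Let $B$ be as in (\ref{loc}), and let $B'$ be the concentric square of side $D=Md$. Then \emph{for every $e\in L^2(B)$ there is $p\in L^2(B')$ with}
\begin{equation}
 \langle p,\psi\rangle=1,\qquad |p|\le C/D,\qquad \|V_{e,p}\|_{C^2}\le CM|e|.\label{pump}
\end{equation}

First fix $e$ with $|e|=1$. Let $\mathcal C$ be the set of $p\in L^2(B')$ with $|p|\le CD$ and $\|V_{e,p}\|_{C^2}\le MD^2$. The restriction of $\zeta$ to $B'$ belongs to $\mathcal C$ with probability at least $\frac12$. Indeed, by (\ref{crude}) each derivative of $V_{e,\zeta}$ of order at most two is Gaussian with variance $O(D^4\log T)$, and it suffices to test $D^C$ points. By isoperimetry and (\ref{HW}), outside probability $\exp(-cD^2/\log T)$ we have $|\zeta|_{B'}\ge cD$ and $\operatorname{dist}(\zeta,\mathcal C)\le|\zeta|_{B'}/2$. Then $\sup_{p\in\mathcal C}|\langle p,\zeta\rangle|\ge cD^2$. This supremum is a seminorm of $\zeta$, so Anderson's inequality gives the same statement for $\psi$.

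To treat all $e$ at once, note that $\hat e$ is a combination of the first $Cd^2$ Hermite functions centered in $B$, up to $O(e^{-d^2})$. A net of accuracy $1/D$ for these states has $\exp(Cd^2\log T)$ elements, which is harmless because $M\gg\log T$. Passing from a net point to $e$ changes $V_{e,p}$ by $O(D^2)$ in $C^2$. Normalizing $p$ proves (\ref{pump}).

Let $\pi_Br$ be the orthogonal projection of $r$ on $1_B\psi$. For squares of side $d_0$, put $e_B=1_Br-\pi_Br$. For the larger ones, up to side $\ell^3$, let $e_B$ be the sum of the projections for the four quarters of $B$, minus $\pi_Br$. Then $\langle e_B,\psi\rangle=0$, and (\ref{loc}) gives $|e_B|\le CT^{-0.4}$. With $p_B$ from (\ref{pump}), define the Hermitian operator
\begin{equation}
 G_\tau=i\sum_B\big(|\hat e_B\rangle\langle\hat p_B|-|\hat p_B\rangle\langle\hat e_B|\big).\label{G}
\end{equation}
The $e_B$ telescope, so that
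\begin{equation}
 r_\tau=-iG_\tau\psi_\tau+\hat o_\tau,\qquad o_\tau=\sum_{\text{side }\ell^3}\pi_Br_\tau,\qquad |o_\tau(z)|\le C\ell^{-3}|\psi_\tau(z)|.\label{top}
\end{equation}
There are $O(\log T)$ scales, and $O(M^2)$ overlapping terms at each. The cost of $G_\tau$ is therefore $O(M^3T^{-0.4}\log T)=O(T^{-1/3})$. Let $W$ be the evolution generated by $G_\tau$ over $-1\le\tau\le0$, with $G_\tau$ held constant between grid points, and put $\tilde U=WU$.

Every scale in (\ref{G}) has the same cost bound, much as in two-dimensional optimal matching \cite{AKT}. We therefore cannot continue in this way up to the size of the torus. Instead, the remainder $o_\tau$ will be carried away by the hyperbolic dynamics itself.

From here on $b$ denotes a dyadic square of side $\ell$. The sign $\lesssim$ means an inequality up to a factor $CT^{C'}$, \emph{with $C'$ independent of $q$}. We fix $q$ so large that the finitely many quantities shown to be $\lesssim1/\ell$ are $o(1/T)$. Put
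\[
 \sigma=\sum_{|t|\le n}\chi_t,\qquad \sigma_b=\int_b\sigma,\qquad \|v\|_*=\max_b\,|v|_b/\sqrt{\sigma_b}.
\]
By (\ref{A1}), $\int_B\sigma\lesssim(D/\ell)^2\sigma_b$ for any square $B\supset b$ of side $D$. In particular, neighboring squares have comparable weights in the sense of $\lesssim$. So do squares related by $f$, because $\sigma\circ f-\sigma=\chi_{-n-1}-\chi_n$ has bounded averages by (\ref{equi}). Equations (\ref{E}) and (\ref{HW}) give $\|\psi_\tau\|_*\lesssim1$.

Choose a partition of unity $\omega_b$, with $\omega_b\ge c$ on $b$, supported in the doubled square, and with $\sqrt{\omega_b}$ of scale $\ell$. Writing $\psi=\psi_0$ from now on, we need the reverse bound
\begin{equation}
 m_b:=\int\omega_b|\psi|^2\gtrsim\sigma_b.\label{low}
\end{equation}
Take $t$ with $\alpha(t/T)=1$, and let $\nu$ be the minimum of $\chi_t$ on the doubled square. Let $E$ be $\sum_{t'}\alpha(t'/T)U^{t'}X^{1/2}$ followed by restriction to $b$, and put $E'e=X^{-1/2}U^{-t}\hat e$ for $e\in L^2(b)$. Then $\|EE'\|\le CT$, and $\operatorname{Tr}EE'=\ell^2+O(\ell)$ by (\ref{K3}) with $X=1$. Equation (\ref{E}) for $1/\chi$ gives $\|E'\|_{\rm HS}^2\le2\ell^2/\nu$. If $P$ projects on the eigenvalues of $EE^\dagger$ above $\nu$, it follows that
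\[
 \ell^2/2\le CT\operatorname{rank}P+\ell\sqrt{2/\nu}\,\|(1-P)E\|_{\rm HS}.
\]
Whichever term dominates, $\operatorname{Tr}\min(EE^\dagger,\nu)\ge c\nu\ell^2/T$. By (\ref{HW}) and (\ref{A1}), $|\psi|_b^2\gtrsim\nu\ell^2\gtrsim\int_b\chi_t$. The remaining times are outer and have $\int_b\chi_t\le C\ell^2$. This proves (\ref{low}).

Let $Y(\rho)=\int\rho(z)|z\rangle\langle z|dz$. For $|\rho|\le1$ and $|\nabla\rho|\le C/\ell$, we claim that
\begin{equation}
 \|\tilde U\|_*\lesssim1,\qquad \|\tilde UY(\rho)-Y(\rho\circ f^{-1})\tilde U\|_*\lesssim\ell^{-1},\qquad \|\tilde U\psi-\psi\|_*\lesssim\ell^{-3}.\label{Ut}
\end{equation}
For $U$ itself the first two bounds hold because $\langle z'|U|z\rangle$ decays faster than any power of $|z'-fz|$. In the same way, $Y(\rho)$ acts as multiplication by $\rho$ up to an error $\lesssim1/\ell$.

Next, $\|[G_\tau,Y(\rho)]\|_*\lesssim1/\ell$. A term of (\ref{G}) supported on a square of side $D$ has norm at most $C/D$. If $D\le\ell$, then $\rho$ varies by only $CD/\ell$ on that square. If $D\ge\ell$, the norm of a state $v$ on that square is $\lesssim(D/\ell)\sqrt{\sigma_b}\|v\|_*$ for each $b$ near it. In both cases we gain $1/\ell$, and the overlaps cost only $CM^2\log T$.

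When $\rho$ is supported near a single $b$, the same count bounds the Hilbert norms of all these errors by $\lesssim\ell^{-1}\sqrt{\sigma_b}\|v\|_*$. In particular, this bounds the rate of change of $\|Y(\omega_b)v\|$ under the evolution generated by $G_\tau$. Since $\sum_bY(\omega_b)=1$, the quantity $\max_b\|Y(\omega_b)v\|/\sqrt{\sigma_b}$ is comparable to $\|v\|_*$ in the sense of $\lesssim$. Gr\"onwall's inequality then bounds the evolution by $\lesssim1$ in this norm. Duhamel's formula and (\ref{top}) give (\ref{Ut}). Comparing the Hilbert norms of $Y(\sqrt{\omega_b})\psi$ and of its image under $\tilde U$, we also find
\begin{equation}
 \Big|\int(\omega_b-\omega_b\circ f^{-1})|\psi|^2\Big|\lesssim\sigma_b/\ell.\label{inv}
\end{equation}

The transport of probability between the squares is described by
\[
 Q_{bb'}=\int\omega_b\,(\omega_{b'}\circ f^{-1})|\psi|^2+c_{bb'},\qquad (\mathcal L\rho)_b=\sum_{b'}Q_{bb'}(\rho_{b'}-\rho_b),
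\]
where $c_{bb'}=\min(\sigma_b,\sigma_{b'})$ for adjacent squares and $c_{bb'}=0$ otherwise. We show that any source can be drained: \emph{if $|S_b|\le m_b$, there are real $\rho_b$ and $\delta$, depending linearly on $S$, with}
\begin{equation}
 (\mathcal L\rho)_b-\delta\,m_b=S_b,\qquad |\rho_b|\lesssim1,\qquad|\delta|\le1.\label{drain}
\end{equation}

Let $h\ge0$ be constant on each square and vanish on at least half of them. Then
\begin{equation}
 \int h^2\sigma\lesssim\int|h-h\circ f^{-1}|^2\sigma\lesssim\mathcal E(h):=\sum_{b,b'}Q_{bb'}(h_b-h_{b'})^2.\label{Poin}
\end{equation}
For the second inequality, (\ref{low}) provides for each $b$ a square $b'$ near $f^{-1}b$ with $Q_{bb'}\gtrsim\sigma_b$. All squares meeting $f^{-1}b$ are joined to $b'$ by boundedly many adjacent steps. For the first inequality, iterate
\[
 \Big(\int h^2\chi_t\Big)^{1/2}\le\Big(\int h^2\chi_{t+1}\Big)^{1/2}+\Big(\int|h-h\circ f^{-1}|^2\chi_{t+1}\Big)^{1/2}
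\]
up to time $n$, where $\int h^2\chi_n\le C\int h^2$. For $j=\lceil2T\rceil$, Eq.~(\ref{mix}) and the condition on the support give $\int h\,(h\circ f^{-j})\le\frac23\int h^2$. Hence $\int h^2\le Cj^2\int|h-h\circ f^{-1}|^2$, and (\ref{Poin}) follows because $\sigma\ge1$.

Now suppose that $(\rho,\delta)$ solves the equation in (\ref{drain}). Evaluating it at the maximum and at the minimum of $\rho$ gives $|\delta|\le1$. To bound $\rho$ we use Stampacchia's truncation argument \cite{Stamp}. Take $h=(\rho-s)_+$, with $s$ not below the median of $\rho$. Then
\[
 2\sum_bm_bh_b\ge-\sum_bh_b(\mathcal L\rho)_b\ge\tfrac12\mathcal E(h)+\tfrac12\sum_{b,b'}(Q_{bb'}-Q_{b'b})h_b^2.
\]
By (\ref{inv}) and (\ref{Poin}), the last term is negligible compared with $\mathcal E(h)$. The Cauchy--Schwarz inequality then gives $\int h^2\sigma\lesssim\int_{h>0}\sigma$. Raising $s$ by an amount $\lesssim1$ therefore halves the weight of $\{\rho>s\}$, and after $O(T)$ such steps this set is empty. The same holds for $-\rho$. Normalizing by $\sum_b\rho_b=0$, we have a square linear system with an a priori bound. It is thus invertible, which proves (\ref{drain}).

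We can now remove the remainder exactly. Given a state $v$ with $\|v\|_*\le1$, solve (\ref{drain}) for $S_b=\operatorname{Re}\int\omega_b\bar\psi v$, which satisfies $|S_b|\lesssim m_b$. Put $\rho=\sum_b\rho_b\omega_b$, and consider the phase space function $g=v-(\rho\circ f^{-1}-\rho-\delta)\psi$. By (\ref{drain}),
\[
 \operatorname{Re}\int\omega_b\bar\psi g=\sum_{b'}F_{bb'},\qquad F_{bb'}=\Big(c_{bb'}+\int\omega_b\omega_{b'}|\psi|^2\Big)(\rho_{b'}-\rho_b).
\]
The flux $F_{bb'}$ is antisymmetric and joins only adjacent squares. Hence
\[
 g=\sum_b\omega_b\Big(g-\frac{\psi}{m_b}\sum_{b'}F_{bb'}\Big)+\sum_{\{b,b'\}}F_{bb'}\Big(\frac{\omega_b}{m_b}-\frac{\omega_{b'}}{m_{b'}}\Big)\psi.
\]
Each term $e$ of these sums has $\operatorname{Re}\langle\psi,e\rangle=0$ and $|e|\lesssim\sqrt{\sigma_b}$. It is supported in a square $B$ of side $5\ell$ around $b$. With $p=1_B\psi/|\psi|_B^2$, the operator
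\[
 |\hat e\rangle\langle\hat p|-|\hat p\rangle\langle\hat e|-\langle\psi,e\rangle\,|\hat p\rangle\langle\hat p|
\]
is anti-Hermitian and sends $\psi$ to $\hat e$. Call the sum of these operators $-iG'$, so that $-iG'\psi=\hat g$. By (\ref{low}) and (\ref{crude}), $\|G'\|_*\lesssim1$ and the cost of $G'$ is $\lesssim\ell^2$. By (\ref{Ut}),
\begin{equation}
 \|(\tilde U-1)Y(\rho)\psi-iG'\psi-\delta\,\psi-v\|_*\lesssim1/\ell.\label{lin}
\end{equation}

The quantities $\rho$, $\delta$ and $G'$ are real-linear functions of $v$. Define
\[
 \phi=\psi+Y(\rho)\psi,\qquad \Phi(v)=e^{-iG'}\tilde U\phi-(1+\delta)\phi.
\]
By (\ref{Ut}) and (\ref{lin}), $\Phi(v)-v$ has Lipschitz constant $\lesssim1/\ell$ on the ball $\|v\|_*\le1/\ell$, and $\|\Phi(0)\|_*\lesssim\ell^{-3}$. The contraction principle gives a zero of $\Phi$ with $\|v\|_*\lesssim\ell^{-3}$. Unitarity forces $\delta=0$, and therefore
\begin{equation}
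 e^{-iG'}W\,U_N(H)\,\phi=e^{i\theta}\phi,\qquad \|\phi-\psi\|\lesssim\ell^{-3}\|\psi\|.\label{eig}
\end{equation}
Thus $\phi$ inherits (\ref{R1})--(\ref{R3}), and the cost of $G'$ is now $\lesssim1/\ell$.

A further factor $\exp(-i\epsilon|\phi\rangle\langle\phi|)$, with $\epsilon$ arbitrarily small, makes the eigenvalue simple, and a constant Hamiltonian restores its phase. This is allowed because every Hermitian matrix has a smooth real symbol. We run all these Hamiltonians in succession, with smooth time profiles, in the interval where $H$ vanishes. This proves the closing statement, and with it the existence part of the result.

It remains to prove the upper bound, for an arbitrary $H\in\mathcal U$. The argument also shows that quantum and classical transport still agree at $C^2$ regularity. We return to the unit torus. The operator $\Op(g)$ depends only on the values of $g$ on the lattice of mesh $1/2N$, and its Hilbert--Schmidt norm is at most $C\sqrt N\sup|g|$. Commuting with a Fourier mode produces a finite difference of the symbol. Taylor's formula then gives
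\[
 2\pi iN[\Op(H_\tau),\Op(a)]=\Op(\{H_\tau,a\})+O(N^{-1/2}\|a\|_{C^4}).
\]

Let $\tilde H$ be $H$ smoothed at scale $N^{-0.01}$, and transport a symbol of scale $N^{-\beta}$ with the flow of $\tilde H$. The defect $g=\{H_\tau-\tilde H_\tau,a_\tau\}$ has size $O(N^{\beta-0.01})$ and gradient $O(N^\beta)$. Smooth $g$ at scale $N^{-0.501}$. Bound the smooth part by the Calder\'on--Vaillancourt theorem, for which six derivatives suffice, and the rest by its Hilbert--Schmidt norm. The result is $\|\Op(g)\|=O(N^{-1/2000})$. Every eigenfunction therefore gives a disc of radius $\varrho\ge N^{-\beta}$ around $y$ at most the probability of the disc of radius $C\varrho$ around $f_Hy$, plus $O(N^{-1/2000})$. Since $x_t$ is isolated in its orbit, the discs of radius $C^jN^{-\beta/2}$ around $x_{t+j}$ are disjoint for $0\le j\le cT$. Hence $\mu_N(\Delta_N(x_t))=O(1/T)$, and the proof is complete.

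We close with the spectral side of the result. The scar function analyzed in Ref.~\onlinecite{WVBB} involves about seven eigenfunctions, whereas by (\ref{eig}) ours is asymptotically a single eigenfunction of the perturbed map. Furthermore, $\theta$ and the large power of four $N$ are arbitrary in the closing statement. No quantization of an individual circuit is needed, because the local balance of flux takes its place. The proof does not cover the stadium, it gives no lower bound on how often the scarred values of $N$ occur, and the perturbations are small in $C^2$ only. It leaves undecided whether a fixed, infinitely differentiable, nonlinear Anosov map of the two-dimensional torus can have scars of this strength.

\end{document}
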